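\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{trm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{dfn}[thm]{Definition}

\newcommand{\bC}{{\mathbb C}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bA}{{\mathbb A}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\dG}{{\check G}}
\newcommand{\dB}{{\check B}}
\newcommand{\dN}{{\check N}}
\newcommand{\dT}{{\check T}}
\newcommand{\dP}{{\check P}}
\newcommand{\dL}{{\check L}}
\newcommand{\bi}{{\mathbf i}}
\newcommand{\bw}{{\mathbf w}}
\newcommand{\Sk}{\operatorname{Sk}}
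\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\title[Local models and intrinsic mirrors]
{Local models of Shimura varieties and intrinsic mirrors of flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the intrinsic mirror family, in the sense of Keel and Yu, of every flag variety $G/P$, in all Lie types and including the large volume limit. It is the closure of Rietsch's Lie-theoretic mirror in an affine cell of the wonderful compactification of the Langlands dual group. Rietsch's superpotential is the sum of the theta functions of the boundary divisors. For minuscule $G/P$ the family is the big cell of an Iwahori local model of Shimura varieties. In particular, the Siegel local model is the mirror of the spinor variety. This gives a geometric reason for the duality between the strata of flag varieties and the cells of local models.
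\end{abstract}

\maketitle

\section{Introduction}
Local models are degenerations of flag varieties which describe the singularities of Shimura varieties at primes of bad reduction (\cite{Go01,PZ13,Zhu14}). In type $A$ their special fibers are the quiver Grassmannians $X(k,n,\omega)$ of Feigin, Lanini and P\"utz \cite{FLP1,FLP2}. The starting point of these two papers is that the cell poset of $X(k,n,1)$ is opposite to that of the totally nonnegative Grassmannian. A similar reversal holds in all types by the work of He and Lam \cite{HL15}. In this paper we show that it is an instance of mirror symmetry: the local model can be reconstructed from the rational curves on the Langlands dual flag variety. We deduce this from a theorem about arbitrary flag varieties. We work over $\bC$ throughout.

Let $G$ be a simple simply connected group with opposite Borel subgroups $B=TN$ and $B_-=TN_-$, Weyl group $W$ and fundamental weights $\varpi_i$, $i\in I$. Let $P\supset B$ be a proper parabolic subgroup, and let $J\subset I$ be the set of nodes outside its Levi subgroup. We write $\bw$ for the longest of the minimal coset representatives of $W/W_P$. The cell $U=N_-\cap B\bw B$ embeds into $Y=G/P$ as the open projected Richardson variety, and its complement $D$ is an anticanonical divisor \cite{KLS14}. For a Grassmannian, $U$ is the open positroid variety.

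The variety $Y$ has two mirrors of very different nature. The first one is enumerative. Following the program of Gross, Hacking, Keel and Siebert (see \cite{GS19}), Keel and Yu \cite{KY23} attach to $(Y,D)$ an algebra $\cA_Y$ over $\bC[q_i:i\in J]$. It has a basis of theta functions $\theta_p$ labeled by certain valuations $p$, and its product is determined by numbers of rational curves in $Y$ with prescribed tangency to $D$.

The second mirror is due to Rietsch \cite{Rie08} (see also \cite{BK07}). Let $\dG$ be the Langlands dual group; its subgroups are marked with a check. The $\varpi_i$ are cocharacters of $\dT$, and we put $h(q)=\prod_{i\in J}\varpi_i(q_i)^{-1}$ and $\dN'=\dN\cap\bw\dN_-\bw^{-1}$. Up to conventions, Rietsch's family and superpotential are
\begin{gather*}
\cZ^\circ=\big\{(u_1,u_2,q)\in\dN'\times\dN\times(\bC^*)^J:\ u_1\bar\bw h(q)u_2\in\dB_-\big\},\\
\cW=\sum_{j\in I}\big(\chi_j(u_1)+\chi_j(u_2)\big),
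\end{gather*}
where $\chi_j:\dN\to\bC$ are the simple root coordinates. Let $\cZ$ be the closure of $\cZ^\circ$ in $\dN'\times\dN\times\bC^J$.

\begin{trm}\label{trm:1}
For every $G$ and $P$ there is an isomorphism $\Spec\cA_Y\simeq\cZ$ over $\bC^J$. It identifies $\cW$ with the sum of the theta functions $\theta_{\ord_E}$, where $E$ runs over the irreducible components of $D$.
\end{trm}

Now assume that $J=\{i\}$ and that $\mu=\varpi_i$ is minuscule. Let $\cM\to\bA^1$ be the Iwahori local model for $\dG$ with general fiber $\dG/\dP$. Its special fiber is a union of affine Schubert varieties $S_w$, one for each torus fixed point $wP\in Y$. Let $\cM^\circ\subset\cM$ be the big cell. This is an affine open subset meeting all Iwahori orbits of the special fiber.

\begin{trm}\label{trm:2}
For minuscule $Y$ there is an isomorphism $\Spec\cA_Y\simeq\cM^\circ$ over $\bA^1$. A theta function $\theta_p$ has nonzero restriction to $S_w\cap\cM^\circ$ if and only if the center of $p$ on $Y$ contains $wP$. The nonzero restrictions form a basis of $\bC[S_w\cap\cM^\circ]$.
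\end{trm}

Thus the zero-dimensional strata of $Y$ become the components of the special fiber, and passing to a larger stratum of $Y$ corresponds to intersecting more components. The theorem covers the Iwahori local models of all split simple groups: the linear, Siegel and orthogonal ones and those of types $E_6$ and $E_7$.

Keel and Yu compare their algebra with the Fock--Goncharov dual for skew-symmetric cluster varieties (see also \cite{AB23}). This does not apply to the groups which are not simply laced, and in particular to the Siegel case. We prove the comparison we need by a direct argument, without scattering diagrams.

\begin{trm}\label{trm:3}
Let $U$ be a smooth affine skew-symmetrizable cluster variety which is admissible in the sense of Definition~\ref{dfn:adm}. Then the mirror algebra of $U$ contains the cluster algebra of the transposed exchange matrix and is contained in its upper cluster algebra.
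\end{trm}

Let us indicate the closest earlier results. The relation of $\cW$ to quantum cohomology is established in \cite{Rie08,LT24,Ch23}. The superpotential was matched with the cluster potential of \cite{GHKK18} for Grassmannians in \cite{RW19} and for simply laced complete flag varieties in \cite{GKS20}. Intrinsic mirror superpotentials of Grassmannians are studied in \cite{Jo25}. For minuscule $Y$ and $q\ne0$, the description of $\cZ^\circ$ by Hecke modifications is due to Lam and Templier \cite{LT24}, who build on \cite{HNY13}. The wonderful compactification was used to study local models in \cite{He13}. Our Proposition~\ref{prop:recip} is of the same nature as the valuative independence and theta reciprocity of \cite{CMMM25}; we give an independent proof.

We note that Theorem~\ref{trm:2} concerns $X(k,n,\omega)$ only for $\omega=1$. We do not treat $\omega>1$, nor the question on totally nonnegative spaces raised in \cite{FLP2}.

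The sections are arranged in the following way. Section~\ref{sec:mirror} recalls the mirror algebras. Theorem~\ref{trm:3} is proved in Section~\ref{sec:cluster}. In Section~\ref{sec:flags} we describe $\cA_Y$ by means of valuations dual to the extremal Pl\"ucker coordinates. Sections~\ref{sec:Rietsch} and~\ref{sec:local} interpret these valuations geometrically and contain the proofs of Theorems~\ref{trm:1} and~\ref{trm:2}.

\section{Mirror algebras}\label{sec:mirror}
\subsection{Counting rational curves}
Let $U$ be a smooth affine variety containing an open torus whose invariant volume form extends to a nowhere vanishing form on $U$. The set $\Sk(U)$ consists of $0$ and of the positive integer multiples of the divisorial valuations along which this form has a pole. The torus identifies $\Sk(U)$ with its cocharacter lattice: a cocharacter $p$ gives the valuation
\[
p\Big(\sum_m c_mx^m\Big)=\min\{\langle m,p\rangle:\ c_m\ne0\}.
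\]
If $F$ is a Cartier divisor on a compactification of $U$, then $p(F)$ denotes the value of $p$ on a local equation of $F$ at the center of $p$.

Let $U\subset\widetilde Y$ be a projective compactification with simple normal crossing boundary. Fix $p_1,\dots,p_n\in\Sk(U)$, $n\ge2$, general points $z_0,\dots,z_n\in\bP^1$ and a general point of $U$. Write each nonzero $p_j$ as $k_j\ord_{E_j}$, where $E_j$ is a boundary component of a suitable blow-up of $\widetilde Y$. We consider the maps from $\bP^1$ which send $z_0$ to the chosen point, meet the open stratum of $E_j$ with order $k_j$ at $z_j$ whenever $p_j\neq0$, and do not meet the boundary elsewhere. Let $\eta(p_1,\dots,p_n;\beta)$ be the number of such maps of class $\beta$.

\begin{thm}[\cite{KY23}, Theorem 1.2 and Sections 15, 16]\label{thm:KY}
The free module over $\bZ[\mathrm{NE}(\widetilde Y)]$ with basis $\theta_p$, $p\in\Sk(U)$, is a commutative associative algebra with unit $\theta_0$ and with the following properties.
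\begin{enumerate}
\item The coefficient of $\theta_0$ in $\theta_{p_1}\cdots\theta_{p_n}$ is $\sum_\beta\eta(p_1,\dots,p_n;\beta)q^\beta$.
\item For a divisor $F$ supported on $\widetilde Y\setminus U$, the formula $\deg q^\beta\theta_p=\beta\cdot F+p(F)$ defines a grading.
\item If $\theta_r$ occurs in $\theta_p\theta_{p'}$, then $r(f)\ge p(f)+p'(f)$ for all nonzero $f\in\bC[U]$.
\end{enumerate}
\end{thm}

\subsection{Two specializations}
Setting all $q^\beta$ equal to $1$ and extending scalars to $\bC$ we obtain the \textbf{mirror algebra} $\cA_U$, which depends only on $U$.

For $Y=G/P$ we choose $\widetilde Y$ mapping to $Y$ and push the curve classes forward to $Y$. This gives the algebra $\cA_Y$. Let $D_i$, $i\in J$, be the $B_-$-stable prime divisors of $Y$. They are components of $D$, and $\beta\mapsto(\beta\cdot D_i)_{i\in J}$ identifies $\mathrm{NE}(Y)$ with $\bZ_{\ge0}^J$. By Theorem~\ref{thm:KY}(2), the injective map
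\[
\cA_Y\to\cA_U[q_i^{\pm1}:i\in J],\qquad q^\beta\theta_p\mapsto\theta_p\prod_{i\in J}q_i^{\beta\cdot D_i+p(D_i)},
\]
is a homomorphism. From now on we use it to identify
\begin{equation}\label{eq:Rees}
\cA_Y=\mathrm{span}\big\{q^d\theta_p:\ d\in\bZ^J,\ d_i\ge p(D_i)\text{ for all }i\in J\big\}.
\end{equation}

\section{Mirrors of cluster varieties}\label{sec:cluster}
\subsection{Notation}
We use the conventions of \cite{FZ07}. A seed consists of variables $A_1,\dots,A_\ell$, a set $K$ of mutable indices and an integer $\ell\times\ell$ matrix $b$ whose $K\times K$ part is skew-symmetrizable. Frozen variables are invertible. Only the columns of $b$ labeled by $K$ enter the exchange relations, but we mutate the whole matrix. We put $X_j=\prod_iA_i^{b_{ij}}$ and $[a]_+=\max(a,0)$. The mutation at $k\in K$ gives
\begin{equation}\label{eq:mut}
\begin{gathered}
A_kA_k'=(1+X_k)\prod_iA_i^{[-b_{ik}]_+},\\
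X_k'=X_k^{-1},\qquad X_j'=X_jX_k^{[b_{kj}]_+}(1+X_k)^{-b_{kj}}\quad(j\ne k).
\end{gathered}
\end{equation}
We need two standard facts (\cite{FZ07,GHKK18}, see also \cite{Qin24}). In each seed, a cluster variable is a monomial $A^g$ times a polynomial in the $X_k$, $k\in K$, with constant term $1$. Moreover, if $g_k=0$, then the mutation of the seed at $k$ does not change the vector $g$.

\begin{dfn}\label{dfn:adm}
A smooth affine variety $U$ with a seed is \textbf{admissible} if
\begin{enumerate}
\item $\bC[U]$ equals both the cluster algebra and the upper cluster algebra;
\item $\det b=\pm1$;
\item for each seed and each $j\in K$ there is a cluster variable $I_j$ whose vector $g$ satisfies $g_k=-\delta_{jk}$ for $k\in K$.
\end{enumerate}
\end{dfn}
Condition (2) is preserved by mutations. Condition (3) holds for both $b$ and $-b$ as soon as one seed has a reddening sequence (see \cite{Qin24}). By (1) the cluster tori are open in $U$ and cover it up to codimension two. Their volume forms agree up to sign, so Section~\ref{sec:mirror} applies to $U$.

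A seed identifies $\Sk(U)$ with a lattice $M$. We define two bases of $M$ by
\[
\varepsilon_i(A_j)=\delta_{ij},\qquad \pi_i(X_j)=\delta_{ij}.
\]
We write $p\le p'$ if $p'-p\in\sum_{k\in K}\bZ_{\ge0}\varepsilon_k$, and we put
\[
C=\{p\in M:\ p(X_k)\ge0\text{ for all }k\in K\}.
\]
The addition, the order and the cone $C$ depend on the seed.

\subsection{Laurent expansions}
\begin{lem}\label{lem:triang}
The product $\theta_p\theta_{p'}$ is equal to $\theta_{p+p'}$ plus a linear combination of $\theta_r$ with $r>p+p'$.
\end{lem}
\begin{proof}
Let $\eta(p_1,\dots,p_n)$ be the coefficient of $\theta_0$ in $\theta_{p_1}\cdots\theta_{p_n}\in\cA_U$, and let $\varphi$ be one of the maps it counts. The function $A_i\circ\varphi$ is nonzero, is regular away from the points $z_j$, and has order at least $p_j(A_i)$ at $z_j$. Hence $\sum_jp_j(A_i)\le0$. For frozen $i$ the same holds for $A_i^{-1}$. Therefore $\eta(p_1,\dots,p_n)=0$ unless $\sum_jp_j\le0$.

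If $\sum_jp_j=0$, then $A_i\circ\varphi$ is a constant multiple of $\prod_j(z-z_j)^{p_j(A_i)}$, and the constants are determined by $\varphi(z_0)$. These formulas do define a curve with the required tangencies. So in this case $\eta(p_1,\dots,p_n)=1$.

Now write $\theta_p\theta_{p'}=\sum c_r\theta_r$ and let $r$ be minimal with $c_r\ne0$. Multiplying by $\theta_{-r}$ and taking the coefficient of $\theta_0$, we get $c_r=\eta(p,p',-r)$. Thus $r\ge p+p'$, and so this inequality holds for all terms. Multiplying by $\theta_{-p-p'}$ instead gives $c_{p+p'}=1$.
\end{proof}

In particular $\cA_U$ is a domain. For $j\in K$ let $g$ be the vector of $I_j$ and put
\[
\delta_j(p)=\langle g,p\rangle-p(I_j)\ge0 .
\]
The function $\delta_j$ vanishes on $C$.

\begin{lem}\label{lem:bound}
If $\theta_r$ occurs in $\theta_p\theta_{p'}$ and $r=p+p'+\sum_{k\in K}n_k\varepsilon_k$, then $n_j\le\delta_j(p)+\delta_j(p')$.
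\end{lem}
\begin{proof}
By Theorem~\ref{thm:KY}(3) we have
$\langle g,p+p'\rangle-n_j=\langle g,r\rangle\ge r(I_j)\ge p(I_j)+p'(I_j)$.
\end{proof}

\begin{cor}\label{cor:Laurent}
There is an embedding $\cA_U\subset\bC[M]$ such that $\theta_p=z^p$ for $p\in C$. For every $p$ one has
\begin{equation}\label{eq:pointed}
\theta_p=z^p+\sum_{r>p}c_rz^r,\qquad c_r\in\bZ .
\end{equation}
\end{cor}
\begin{proof}
By the two lemmas, $\theta_p\theta_{p'}=\theta_{p+p'}$ for $p,p'\in C$. Hence $\cA_U$ contains the monoid algebra $\bC[C]$. Fix $p\in M$. For $p_0\in C$ the product $\theta_{p_0}\theta_p$ only involves $\theta_{p_0+r}$ with $r\ge p$ in a finite set independent of $p_0$. If all $p_0(X_k)$, $k\in K$, are large, then this product lies in $\bC[C]$. So inverting the $\theta_{p_0}$ turns $\cA_U$ into $\bC[M]$, and \eqref{eq:pointed} follows from Lemma~\ref{lem:triang}.
\end{proof}

\subsection{Exchange relations}
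\begin{proof}[Proof of Theorem~\ref{trm:3}]
For each seed we put $\check A_i=\theta_{\pi_i}=z^{\pi_i}$. By Corollary~\ref{cor:Laurent}, $\cA_U$ consists of Laurent polynomials in the $\check A_i$ and contains the inverses of the frozen ones. It remains to show that under a mutation of the seed the $\check A_i$ mutate according to the matrix $b^T$.

We mutate at $k$ and mark the new objects with a prime. Since $p(1+X_k)=\min(0,p(X_k))$, formulas \eqref{eq:mut} give $\pi_i'=\pi_i$ for $i\ne k$, and
\[
\pi'_k(X_k)=-1,\qquad\pi_k'(X_j)=[-b_{kj}]_+\quad(j\ne k).
\]
For $j\in K\setminus\{k\}$ the variable $I_j$ has the same monomial $A^g$ in both seeds. As $\pi'_k\in C'$, it follows that $\delta_j(\pi'_k)=0$. By Lemma~\ref{lem:bound} the product $\theta_{\pi_k}\theta_{\pi_k'}$ only involves the points
\[
r_n=\pi_k+\pi'_k+n\varepsilon_k,\qquad n\ge0,
\]
where the sum is taken in the old seed. We have $r_n(X_k)=0$, so \eqref{eq:mut} yields
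\[
r_n(A'_k)=\pi_k(A'_k)+\pi'_k(A'_k)+1-n .
\]
Thus in the new seed $r_n=\pi_k+\pi'_k+(1-n)\varepsilon'_k$. Applying Lemma~\ref{lem:triang} in both seeds, we see that only $r_0$ and $r_1$ occur, each with coefficient $1$. Finally, $r_0(X_j)=[-b_{kj}]_+$ and $r_1(X_j)=[b_{kj}]_+$. Hence both points lie in $C$ and
\[
\check A_k\check A'_k=\prod_j\check A_j^{[-b_{kj}]_+}+\prod_j\check A_j^{[b_{kj}]_+}.\qedhere
\]
\end{proof}

\subsection{Two inequalities}
A character $m$ of the cluster torus of $U$ defines a valuation of $\bC[M]$, namely $m(\sum c_rz^r)=\min\{\langle m,r\rangle:c_r\ne0\}$. Let $f\in\bC[U]$ be written as a Laurent polynomial in our seed. We call an exponent $m$ of $f$ \textbf{leading} if there is $p_0\in M$ with $p_0(X_k)>0$ for all $k\in K$, such that $m$ is the only exponent of $f$ at which $\langle\cdot,p_0\rangle$ is minimal.

\begin{lem}\label{lem:ineq}
If $m$ is a leading exponent of $f\in\bC[U]$, then $m(\theta_p)\ge p(f)$ for all $p\in\Sk(U)$.
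\end{lem}
\begin{proof}
Write $\theta_p=\sum c_rz^r$ and replace $p_0$ by a large multiple. Then $\theta_{p_0}\theta_p=\sum c_r\theta_{p_0+r}$, and $(p_0+r)(f)=\langle m,p_0+r\rangle$ whenever $c_r\ne0$. Theorem~\ref{thm:KY}(3) gives $\langle m,p_0+r\rangle\ge\langle m,p_0\rangle+p(f)$.
\end{proof}

Assume now that the matrix $b^T$ defines an admissible variety $V$. Then $\cA_U=\bC[V]$, and the situation is symmetric. Indeed, $\check X_j=\prod_i\check A_i^{b_{ji}}=z^{\varepsilon_j}$. The set $\Sk(V)$ is the character lattice of the torus of $U$, and the basis dual to the $\check X_j$ consists of the exponents of the $A_j$. So Theorem~\ref{trm:3} gives $\cA_V=\bC[U]$. The corresponding theta functions $\check\theta_m\in\bC[U]$ are equal to $A^m$ times a polynomial in the $X_k$, $k\in K$, with constant term $1$. Lemma~\ref{lem:ineq} for $V$ reads as follows.

\begin{cor}\label{cor:ineq}
If $p$ is a leading exponent of $F\in\bC[V]$, then $p(\check\theta_m)\ge m(F)$ for all $m\in\Sk(V)$.
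\end{cor}

\section{Flag varieties}\label{sec:flags}
\subsection{Unipotent cells}
Let $c_{ij}=\langle\alpha_i^\vee,\alpha_j\rangle$ be the Cartan matrix of $G$. In both $G$ and $\dG$ we denote the simple root subgroups by $x_i(t)$ and $y_i(t)$. We put $\bar s_i=x_i(-1)y_i(1)x_i(-1)$ and define $\bar w$ using a reduced word.

Let $\bi=(i_1,\dots,i_\ell)$ be a reduced word for $w\in W$. The products $y_{i_1}(t_1)\cdots y_{i_\ell}(t_\ell)$ with $t_k\ne0$ form an open torus in the smooth affine variety $U_w=N_-\cap BwB$. Let $k^-$ and $k^+$ be the previous and the next occurrence of the letter $i_k$, and let $K$ be the set of $k$ for which $k^+$ exists. We introduce the unitriangular matrices
\[
\partial_{kj}=\delta_{kj}-\delta_{k^-,j},\qquad
\Gamma_{kj}=\begin{cases}c_{i_ji_k},&j<k,\\ \delta_{kj},&j\ge k.\end{cases}
\]
We define monomials $A_k$ and $X_k$ in the $t_j$ by
\begin{equation}\label{eq:seed}
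\log t=-\Gamma\partial\log A,\qquad\log X=\partial^T\log t=-\partial^T\Gamma\partial\log A .
\end{equation}
The first formula is the Chamber Ansatz, and $X_k=t_k/t_{k^+}$ for $k\in K$. The second one defines a matrix $b$ with $\det b=\pm1$. Up to a common sign, its columns labeled by $K$ form the exchange matrix of \cite{BFZ05}. It is known that $\bC[U_w]$ is the cluster algebra and the upper cluster algebra of this seed, and that a reddening sequence exists (\cite{BFZ05,SW21,CG25}). Hence $U_w$ is admissible.

In the dual group we put
\[
V_w=\dB_-\cap\dN\bar w\dN,\qquad\xi_i(e)=y_i(e^{-1})\alpha_i(e)=x_i(e)\bar s_ix_i(e^{-1}).
\]
The products $\xi_\bi(e)=\xi_{i_1}(e_1)\cdots\xi_{i_\ell}(e_\ell)$ form an open torus in $V_w$. The projection $\dB_-=\dN_-\dT\to\dN_-$ identifies $V_w$ with the unipotent cell of $w$ in $\dG$ (see \cite{BZ01}). An element $x\in V_w$ is determined by each of the cosets $x\dB$ and $\dB x$.

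\begin{prop}\label{prop:dual}
The matrix $b^T$ defines the admissible variety $V_w$. We have $\cA_{U_w}=\bC[V_w]$, and $z^p=\prod_ke_k^{p(t_k)}$ in the coordinates $\xi_\bi(e)$.
\end{prop}
\begin{proof}
The transposed seed has $\log\check X=-\partial^T\Gamma^T\partial\log\check A$. Let $\check\Gamma$ be the matrix $\Gamma$ for $\dG$. Then $\Gamma^T+\check\Gamma=(c_{i_ki_j})_{k,j}$, and the rows $k$ and $k^+$ of this matrix coincide. So for $k\in K$ the $k$-th rows of $-\partial^T\Gamma^T\partial$ and of $\partial^T\check\Gamma\partial$ are equal. Thus the transposed seed has the same exchange relations as the seed \eqref{eq:seed} for the unipotent cell of $\dG$, whose coordinates are $\log\check t=-\check\Gamma\partial\log\check A$. Moreover, $\check X_k=\check t_{k^+}/\check t_k$ for $k\in K$.

Put $\log e=\partial\log\check A$. Then $z^p=\prod_i\check A_i^{p(X_i)}=\prod_ke_k^{p(t_k)}$ and $\check t_k=e_k^{-1}\prod_{j<k}e_j^{-c_{i_ki_j}}$. Moving the torus factors of $\xi_\bi(e)$ to the right, we find that $\xi_\bi(e)\in y_{i_1}(\check t_1)\cdots y_{i_\ell}(\check t_\ell)\dT$. It remains to apply Theorem~\ref{trm:3}.
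\end{proof}

\subsection{Extremal Pl\"ucker coordinates}
From now on $U=U_\bw$ and $V=V_\bw$. We fix a reduced word for $\bw$ and the resulting isomorphism $\cA_U=\bC[V]$.

For $i\in J$ let $W^i$ be the set of minimal coset representatives modulo the stabilizer of $\varpi_i$. For $w\in W^i$ one has $\bw=yw$ with $\ell(\bw)=\ell(y)+\ell(w)$. Let $\Delta_{w\varpi_i}$ be the extremal Pl\"ucker coordinate of weight $w\varpi_i$ and put
\[
f_{w,i}=\Delta_{w\varpi_i}/\Delta_{\varpi_i}\in H^0(Y,\mathcal O(D_i))\subset\bC[U].
\]
The extremal coordinates have no common zero, so
\begin{equation}\label{eq:bpf}
-p(D_i)=\min_{w\in W^i}p(f_{w,i}).
\end{equation}
Let $m_{w,i}$ be the exponent of the top monomial of $f_{w,i}$ for the lexicographic order with $t_\ell>\dots>t_1$. It is a leading exponent: take $p_0(t_k)=-a^k$ with $a\gg0$. We regard $m_{w,i}$ as a valuation on $V$. Its value on $e_k$ is the exponent of $t_k$ in the top monomial.

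\begin{lem}\label{lem:val}
Let $\lambda=\varpi_i$. The valuation $m_{w,i}$ is the order in $q$ after the substitution
\[
x=x_1\cdot(w\lambda)(q)^{-1}\cdot x_2\cdot\lambda(q),
\]
where $(x_1,x_2)$ is the generic point of $V_y\times V_w$.
\end{lem}
\begin{proof}
Every reduced word $\bi$ for $\bw$ defines a valuation of $V$ by the above rule, and we first claim that it does not depend on $\bi$. The extremal minor $f_{w,i}$ belongs to the dual canonical basis, and its top exponent is its string parameter for the reversed word. By \cite[Theorem 5.2]{BZ01}, string parameters change by the tropicalization of the transition maps between the products of the elements $y_j(e)\alpha_j(e)^{-1}$ in $\dG$. (The theorem is stated for the longest element. We complete all words by a fixed word on the left; the additional parameters are zero by the computation below.) Let $\iota$ be the anti-automorphism of $\dG$ which fixes all $x_j(t)$, $y_j(t)$ and inverts $\dT$. It reverses the words and sends $y_j(e)\alpha_j(e)^{-1}$ to $\xi_j(e)$. This proves the claim.

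So we may assume that $(i_{a+1},\dots,i_\ell)$ is a word for $w$. Put $n_k=\langle\alpha_{i_k}^\vee,s_{i_{k+1}}\cdots s_{i_\ell}\lambda\rangle$ for $k>a$. We apply $y_{i_\ell}(t_\ell),\dots,y_{i_{a+1}}(t_{a+1})$ to a highest weight vector of weight $\lambda$ and keep the top power of the variable at each step. The result is $\prod_{k>a}t_k^{n_k}$ times the extremal vector of weight $w\lambda$. Hence this product is the top monomial of $f_{w,i}$, and $m_{w,i}$ is given by the substitution $e_k\mapsto q^{n_k}e_k$ for $k>a$.

For any cocharacter $\nu$ of $\dT$ one has
\[
(s_j\nu)(q)^{-1}\,\xi_j(e)\,\nu(q)=\xi_j\big(q^{\langle\alpha_j^\vee,\nu\rangle}e\big),
\]
since both sides lie in $V_{s_j}$ and have the same component in $\dT$. The product of these identities over $k>a$ gives the lemma.
\end{proof}

\begin{prop}\label{prop:recip}
For every nonzero $F=\sum c_p\theta_p\in\bC[V]$ one has
\[
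m_{w,i}(F)=\min\{p(f_{w,i}):\ c_p\ne0\}.
\]
\end{prop}
\begin{proof}
Put $m=m_{w,i}$ and $f=f_{w,i}$. The inequality $\ge$ is Lemma~\ref{lem:ineq}.

Next we show that $\check\theta_m$ is proportional to $f$. The volume form of $U$ has at most simple poles along $D$. Since $D$ is anticanonical, it has a pole along each component $E$. So $p=\ord_E$ lies in $\Sk(U)$. By \eqref{eq:pointed} it is a leading exponent of $\theta_p$. Corollary~\ref{cor:ineq}, Lemma~\ref{lem:ineq} and \eqref{eq:bpf} give
\[
\ord_E(\check\theta_m)\ge m(\theta_p)\ge p(f)\ge-\ord_E(D_i).
\]
Hence $\check\theta_m$ belongs to the irreducible $G$-module $H^0(Y,\mathcal O(D_i))$. The $X_k$, $k\in K$, are $T$-invariant, so $\check\theta_m$ is a weight vector. It shares the monomial $A^m$ with $f$ and therefore has the same extremal weight. This weight has multiplicity one.

Now choose a generic linear form on $M$ which is positive on all $\varepsilon_k$, $k\in K$. Let $p$ minimize it among the points with $c_p\ne0$. By \eqref{eq:pointed}, $p$ is a leading exponent of $F$. Corollary~\ref{cor:ineq} gives $p(f)=p(\check\theta_m)\ge m(F)$. Then $m(\theta_p)\ge m(F)$ by Lemma~\ref{lem:ineq}, and so $m(F-c_p\theta_p)\ge m(F)$. By induction on the number of terms, $p(f)\ge m(F)$ whenever $c_p\ne0$.
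\end{proof}

We extend $m_{w,i}$ to a valuation $v_{w,i}$ of $\bC[V][q_j^{\pm1}:j\in J]$ by
\[
v_{w,i}\Big(\sum_dq^dF_d\Big)=\min_d\big(d_i+m_{w,i}(F_d)\big).
\]
Combining \eqref{eq:Rees}, \eqref{eq:bpf} and Proposition~\ref{prop:recip} we obtain the following.

\begin{cor}\label{cor:AY}
The algebra $\cA_Y$ consists of the regular functions $F$ on $V\times(\bC^*)^J$ such that $v_{w,i}(F)\ge0$ for all $i\in J$ and $w\in W^i$.
\end{cor}

\section{The Rietsch family}\label{sec:Rietsch}
Let $\dP\supset\dB$ be the parabolic subgroup attached to $J$ and let $\dL$ be its Levi subgroup. The group $\dN_L=\dN\cap\dL$ commutes with $h(q)$, and $\bw\dN_L\bw^{-1}\subset\dN$. Hence any product $u_1\bar\bw h(q)u_2$ with $u_1,u_2\in\dN$ can be rewritten uniquely with $u_1\in\dN'$, and this operation does not depend on $q$. We identify a point of $\cZ^\circ$ with the corresponding element $g\in\dB_-$. The map $(x,q)\mapsto g=xh(q)$ is an isomorphism $V\times(\bC^*)^J\simeq\cZ^\circ$. Our aim is to show that the $v_{w,i}$ are exactly the valuations of the components of $\cZ\setminus\cZ^\circ$.

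\subsection{The boundary}
\begin{lem}\label{lem:normal}
The variety $\cZ$ is normal. For $i\in J$ the divisor $\{q_i=0\}\subset\cZ$ has at most $|W^i|$ irreducible components.
\end{lem}
\begin{proof}
Let $\mathbf X$ be the wonderful compactification of the adjoint group $\dG$, and let $\mathbf B\subset\mathbf X$ be the closure of $\dB_-$. The variety $\mathbf B$ is normal \cite{BP00}. Its intersection with the $i$-th boundary divisor has $|W^i|$ components. Each of them is the closure of a $\dB_-\times\dB_-$-orbit contained in the open $\dG\times\dG$-orbit $O_i$ of this divisor \cite[\S\S1--2]{Sp02}.

The big cell of $\mathbf X$ is $\dN_-\times\bA^I\times\dN$, where $\bA^I$ is the partial compactification of $\dT$ whose coordinates are the inverses of the simple roots. Let $\Omega$ be the translate by $\bar\bw$ of
\[
(\bar\bw^{-1}\dN'\bar\bw)\times\big(\bC^J\times(\bC^*)^{I\setminus J}\big)\times\dN .
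\]
It is smooth, transversal to the $\dG\times\dG$-orbits, and meets each of them in at most one $\dB\times\dB$-orbit. The Lie algebras of $\dB$ and $\dB_-$ span that of $\dG$, so the action map $(\dB_-\times\dB_-)\times\Omega\to\mathbf X$ is smooth. The preimage of $\mathbf B$ is $(\dB_-\times\dB_-)\times(\Omega\cap\mathbf B)$. It follows that $\Omega\cap\mathbf B$ is normal and that $\Omega\cap\dB_-$ is dense in it. Using right multiplication by $(\bC^*)^{I\setminus J}\subset\dT$ we get
\[
\Omega\cap\mathbf B\simeq\cZ\times(\bC^*)^{I\setminus J}.
\]
So $\cZ$ is normal.

By smoothness, the generic point of each component of $\{q_i=0\}$ lies in one of the $|W^i|$ orbits above. Such an orbit meets the $\dB\times\dB$-orbit $\Omega\cap O_i$ in an irreducible or empty set. This follows from \cite{Ric92}, because the stabilizers of the points of $O_i$ are connected.
\end{proof}

\begin{lem}\label{lem:centers}
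Each $v_{w,i}$ has a center on $\cZ$, and this center is a component of $\{q_i=0\}$.
\end{lem}
\begin{proof}
Put $\lambda=\varpi_i$, $\tau=(w\lambda)(q_i)^{-1}$ and $h'=\prod_{j\ne i}\varpi_j(q_j)^{-1}$. By Lemma~\ref{lem:val}, $v_{w,i}$ is the order in $q_i$ after the substitution
\begin{equation}\label{eq:subst}
g=x_1\tau x_2h',\qquad(x_1,x_2)\in V_y\times V_w .
\end{equation}
It suffices to show that \eqref{eq:subst} extends over $q_i=0$ to a morphism to $\cZ$ which is injective on $\{q_i=0\}$.

Put $N^+=\dN\cap w\dN w^{-1}$ and $N^-=\dN\cap w\dN_-w^{-1}$, so that $\dN=N^-N^+$. Since the lengths of $y$ and $w$ add up, we have $\dN\cap y^{-1}\dN_-y\subset N^+$ and $yN^-y^{-1}\subset\dN$. The cocharacter $w\lambda$ is nonnegative on the roots of $N^+$. It is strictly negative on the roots of $N^-$, because $w\in W^i$. Write
\[
x_1=u\bar yn_1,\qquad x_2=n_2\bar wu',
\]
with $u,u'\in\dN$, $n_1\in\dN\cap y^{-1}\dN_-y$ and $n_2\in N^-$. The element $\tau^{-1}n_1\tau$ is regular at $q_i=0$. Hence so are the factors in
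\[
(\tau^{-1}n_1\tau)n_2=n^-n^+,\qquad n^\pm\in N^\pm ,
\]
and $\tau n^-\tau^{-1}$ tends to $1$. We obtain $g=u_1\bar\bw h(q)u_2$ with
\[
u_1=u\cdot\bar y\tau n^-\tau^{-1}\bar y^{-1},\qquad u_2=h'^{-1}(\bar w^{-1}n^+\bar w)u'h' .
\]
Both elements lie in $\dN$ and are regular at $q_i=0$. This gives the extension.

Let $q_i=0$. Then $u_1=u$. The point of $\cZ$ determines the flag $u_1\bar\bw\dB=x_1\bar w\dB$. As the lengths add up, this flag determines $x_1\dB$, hence $x_1$, $u$ and $n_1$. The limit $n_0$ of $\tau^{-1}n_1\tau$ centralizes $w\lambda$, so it normalizes $N^-$. Therefore $n^+=n_0$. Since $u_1=u$ is known, the point of $\cZ$ determines $u_2$, hence $u'$. Finally, $\dB x_2=\dB\bar wu'$ determines $x_2$.
\end{proof}

The exponents $m_{w,i}$, $w\in W^i$, have different $T$-weights, and $v_{w,i}(q_i)=1$. So the valuations $v_{w,i}$ are pairwise non-proportional. By Lemmas~\ref{lem:normal} and~\ref{lem:centers} they are, up to positive factors, the orders along all components of $\cZ\setminus\cZ^\circ$. Since $\cZ$ is normal, Corollary~\ref{cor:AY} gives
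\[
\cA_Y=\bC[\cZ].
\]
This proves the first claim of Theorem~\ref{trm:1}.

\subsection{The superpotential}
The group $\dN'$ contains $|J|$ simple root subgroups. So $\cW$ has $|I|+|J|$ terms: all $\chi_j(u_2)$ and $|J|$ of the $\chi_j(u_1)$.

\begin{lem}\label{lem:terms}
Each term of $\cW$ is a Laurent polynomial in the $e_k$ and $q_i$ with nonnegative integer coefficients, and it is nonzero modulo every prime.
\end{lem}
\begin{proof}
Each term is a monomial in $q$ times a function of $x\in V$, so we may put $q=1$. Then $u_2$ is the right factor in the Gauss decomposition of $\bar\bw^{-1}x$, and $\chi_j(u_2)$ is a generalized minor of $x=\xi_\bi(e)$. Its coefficients are nonnegative integers \cite[\S5]{BZ01}.

Over any algebraically closed field, $x\mapsto u_2$ is an injective map from $V$ to the irreducible variety $\dN\cap\dB_-\bw^{-1}\dB_-$ of the same dimension. This variety contains the products $x_{i_\ell}(t_\ell)\cdots x_{i_1}(t_1)$ with $t_k\neq0$. Every letter occurs in $\bi$, so $\chi_j$ does not vanish on it. The terms $\chi_j(u_1)$ are treated in the same way after applying the anti-automorphism $\iota$.
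\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{trm:1}]
We compare two gradings of $\cA_Y=\bC[\cZ]$.

The first one is given by Theorem~\ref{thm:KY}(2) for all components of $D$. The degrees lie in the positive orthant, and the degrees of the $\theta_{\ord_E}$ are the standard basis vectors. The $D_i$ and the divisors of the $|I|$ frozen variables form a basis of the group of divisors supported on $D$. Hence this is the grading of Laurent polynomials by the lattice
\[
\Lambda=(\bZ^J\oplus M)/\langle\varepsilon_k:\ k\in K\rangle
\]
of rank $|I|+|J|$.

The second one comes from the action $g\mapsto h_1gh_2$ of the torus formed by the pairs $(h_1,h_2)\in\dT^2$ with $\bw^{-1}(h_1)h_2$ central in $\dL$. The weights of the terms of $\cW$ form a basis of its character lattice. All root coordinates of $u_1,u_2$ and all $q_i$ have nonnegative weights in this basis. Those which are not terms of $\cW$ involve at least two basis vectors. So the weights of $\bC[\cZ]$ span the positive orthant, and the part of $\bC[\cZ]$ on each extremal ray is a polynomial ring in one term of $\cW$.

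The torus rescales the coordinates $e_k,q_i$ and fixes $z^{\varepsilon_k}=\check t_{k^+}/\check t_k$ for $k\in K$. Therefore the second grading is obtained from the first one by a linear map on $\Lambda$. By Lemma~\ref{lem:terms} this map has full rank, so it is injective. Hence the extremal rays of the two gradings correspond to each other. Let $E$ be a component of $D$, and let $\chi$ be the term of $\cW$ on the same ray. Then $\theta_{\ord_E}$ is a multiple of a power of $\chi$. Its degree is a primitive vector, so $\chi=c\,\theta_{\ord_E}$. By \eqref{eq:pointed} the theta function has integer coefficients, one of which is $1$. Lemma~\ref{lem:terms} now gives $c=1$.
\end{proof}

\section{Local models}\label{sec:local}
In this section $J=\{i\}$ and $\mu=\varpi_i$ is minuscule. We write $q=q_i$ and $v_w=v_{w,i}$.

\subsection{The big cell}
We use the Iwahori group scheme on $\bA^1$ given by $\dB_-$ at the origin. Its affine Grassmannian is a family over $\bA^1$. The fiber over $q\ne0$ is the affine Grassmannian of $\dG$ at $q$, and the fiber over $0$ is the affine flag variety. The local model $\cM$ is the closure of $\dG/\dP\times\bC^*$, where $\dG/\dP$ is the orbit of the coweight $-\mu$.

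By \cite{Zhu14,PZ13} the variety $\cM$ is normal and projective over $\bA^1$. Its special fiber is the reduced union of the Schubert varieties $S_w$ of the translations by $-w\mu$, $w\in W^i$. For $\dG=PGL_n$ the special fiber is one of the varieties $X(k,n,1)$ \cite[Theorem 3]{FLP2}.

A point of $\cM$ is a modification of the trivial bundle on $\bP^1$ equipped with the reductions $\dB_-$ at $0$ and $\dB$ at $\infty$. So $\cM$ maps to a component of the smooth stack of $\dG$-bundles with Borel reductions at these two points. The points of this stack correspond to the opposite Schubert cells of the affine flag variety (see \cite[\S1]{HNY13}). The \textbf{big cell} $\cM^\circ$ is the preimage of the open point. Its special fiber is cut out by the open opposite cell, so it meets every Iwahori orbit in $\bigcup S_w$.

\begin{lem}\label{lem:bigcell}
The variety $\cM^\circ$ is affine, and $g\mapsto(g\dP,q)$ is an isomorphism from $\cZ^\circ$ onto $\cM^\circ\cap\{q\ne0\}$.
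\end{lem}
\begin{proof}
Let $q\ne0$, and let $Q$ be the parabolic subgroup corresponding to a point of $\dG/\dP$. The modified bundle is induced from $\mathcal O(1)$ by a minuscule cocharacter. Evaluating its automorphisms at $0$ and $\infty$, we get all pairs in $Q\times Q$ with the same image in the Levi quotient. The pair $(\dB_-,\dB)$ lies in the open orbit of this group if and only if both Borel subgroups are in general position with respect to $Q$ and they induce opposite Borel subgroups of the Levi quotient. This means that $Q$ is the image of a flag in $(\dB\bw\dB\cap\dB_-\dB)/\dB\simeq V$. The second claim follows.

The complement of $\cM^\circ$ is the pullback of an effective divisor on the stack. On the special fiber this divisor restricts to the sum of all opposite Schubert divisors, which is ample. On the other fibers it is ample because $\dG/\dP$ has Picard rank one. Hence $\cM^\circ$ is affine.
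\end{proof}

\subsection{The components}
\begin{lem}\label{lem:components}
The valuation $v_w$ is the order of vanishing along $S_w$.
\end{lem}
\begin{proof}
The orbit of the section $w\dP$ under the Iwahori group scheme is parametrized by
\[
(a,q)\mapsto\Big(\prod_{\alpha<0}x_\alpha(a_\alpha)\prod_{\alpha>0}x_\alpha(qa_\alpha)\,w\dP,\ q\Big),
\]
where $\alpha$ runs over the roots of $\dG$ with $\langle\alpha,w\mu\rangle=-1$. This map to $\cM$ is birational and sends $\{q=0\}$ onto the open cell of $S_w$. Hence the order along $S_w$ is the order along the exceptional divisor of the blow-up of $\dG/\dP\times\bA^1$ at the generic point of $\dB_-w\dP/\dP\times\{0\}$.

We use the notation of Lemma~\ref{lem:centers}. The group $N^-$ is abelian, and $N^-w\dP$ is transversal to the cell $\dB_-w\dP/\dP$. The substitution \eqref{eq:subst} gives
\[
g\dP=x_1\exp(q\log n_2)\,w\dP .
\]
So it lifts to the blow-up. At $q=0$ the lift sends $(x_1,x_2)$ to the point $x_1w\dP$ together with the normal vector $x_1\cdot\log n_2$. The point lies in $\dB\bw\dP/\dP\simeq\dB\bw\dB/\dB$, so it determines $x_1$ as before. The normal vector then determines $n_2$, hence $x_2$. Thus $\{q=0\}$ maps injectively to the exceptional divisor, and therefore dominates it. Both valuations are equal to $1$ on $q$, so they coincide.
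\end{proof}

\begin{proof}[Proof of Theorem~\ref{trm:2}]
The variety $\cM^\circ$ is normal and affine. By Lemmas~\ref{lem:bigcell} and~\ref{lem:components}, $\bC[\cM^\circ]$ consists of the functions on $\cZ^\circ$ on which all $v_w$ are nonnegative. By Corollary~\ref{cor:AY} this is $\cA_Y$.

Under \eqref{eq:Rees} the basis element $q^\beta\theta_p$ of $\cA_Y$ becomes $q^{\beta+p(D_i)}\theta_p$. By Proposition~\ref{prop:recip}, the value of $v_w$ on it is
\[
\beta+p(D_i)+p(f_{w,i})=\beta+p(\operatorname{div}\Delta_{w\mu}).
\]
The same proposition shows that the ideal $\{v_w>0\}$ of $S_w$ is spanned by the basis elements it contains. These are the elements with $\beta>0$ and those for which $\Delta_{w\mu}$ vanishes on the center of $p$. The center is a closed $T$-stable subvariety of $Y$. A cocharacter of $T$ contracts the chart $\{\Delta_{w\mu}\ne0\}$ to $wP$. So the center meets this chart if and only if it contains $wP$.
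\end{proof}

\begin{rem}
Since the ideals are spanned by basis elements, the same description holds for intersections. Let $\Pi\subset Y$ be a projected Richardson variety, for instance a positroid variety. The coordinate ring of $\cM^\circ\cap\bigcap_{wP\in\Pi}S_w$ has a basis formed by the $\theta_p$ whose centers contain all torus fixed points of $\Pi$. This assignment reverses inclusions.
\end{rem}

\begin{example}
Let $Y=\bP^2$ and $\bi=(2,1)$. The functions $f_{w,1}$ are $1$, $t_2$ and $t_1t_2$. So the three valuations take the values $(0,0)$, $(0,1)$ and $(1,1)$ on $(e_1,e_2)$. We get
\[
\cA_Y=\bC\big[e_1,\ e_2/e_1,\ q/e_2\big],\qquad\cW=e_1+\frac{e_2}{e_1}+\frac q{e_2}.
\]
The product of the three generators is $q$. The special fiber is the union of three planes, which are open in the three components of $X(1,3,1)$.
\end{example}

\begin{example}
Let $G=\mathrm{Spin}_{2g+1}$ and let $Y$ be the variety of maximal isotropic subspaces of $\bC^{2g+1}$. Then $\dG=PGSp_{2g}$, and $\dG/\dP$ is the Lagrangian Grassmannian. In this case $\cM$ is the equal characteristic local model for the moduli space of principally polarized abelian varieties of dimension $g$ with Iwahori level structure. By Theorem~\ref{trm:2}, the coordinate ring of its big cell is determined by the numbers $\eta(p_1,\dots,p_n;\beta)$ of rational curves on the spinor variety $Y$.
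\end{example}

\end{document}
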